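\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[margin=2.8cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\tM}{\widetilde M}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclareMathOperator{\tail}{tail}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

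\title[Moment bounds in nonpositive curvature]{Moment bounds and a gap theorem
for geodesic flows in nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the closed rank one manifolds of nonpositive curvature, in any
dimension, on which the ergodic integrals of the geodesic flow have moments of
Gaussian size for the Liouville measure. Either large deviations are exponential
and the central limit theorem holds with convergence of all moments, or a
geometric obstruction forces polynomial deviations of order bounded in terms of
the dimension. On every such manifold, the moment bounds of Gou\"ezel and
Melbourne are equivalent to a single tail estimate.
\end{abstract}

\maketitle

\section{Statement of results}

Let $M$ be a closed connected $C^\infty$ Riemannian manifold of dimension
$n\geq2$, with nonpositive sectional curvature. Its geodesic flow $\phi_t$ acts on
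the unit tangent bundle $SM$ and preserves the Liouville probability measure
$\mu$. We are interested in the size of the ergodic integrals
$S_Tf=\int_0^Tf\circ\phi_t\dd t$ of a H\"older function with zero mean. In
negative curvature, they obey the central limit theorem~\cite{Rat}, and their
$p$-th moments are $O(T^{p/2})$~\cite{MT}. Zero curvature can create traps. On a
surface containing a flat cylinder, the geodesics that are almost parallel to its
closed geodesics stay in the cylinder for a time $T$ with probability about $1/T$.
They may thus contribute $T^{p-1}$ to the $p$-th moment.

For a Young tower whose return time has tails $O(k^{-q})$, Gou\"ezel and
Melbourne~\cite{GM} found the optimal bounds for all moments. There is a
transition at a critical exponent, above which the growth is $T^{p-q+1}$. To use
their theorem on a given system, one has to build a tower and to estimate its
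tails. For geodesic flows that are not Anosov, this has been done on some surfaces
with a rotationally symmetric trap~\cite{LMM1,LMM2}. In higher dimension,
hyperbolicity may fail on a very complicated set, and it has not been known which
manifolds have a transition at all. We prove that the bounds of~\cite{GM} are
governed by one geometric quantity on every rank one manifold, and we characterize
the manifolds without a transition.

\medskip

We need some notation. For $x\in SM$, let $\gamma_x$ be its geodesic and let
$\K_x=-R(\cdot,x)x\geq0$, so that the Jacobi equation is $J''=\K J$. Let
$N(x)\subset x^\perp$ be the space of initial values of the normal Jacobi fields
that are parallel along the whole of $\gamma_x$. The vector $x$ is \emph{singular}
if $N(x)\neq0$. Throughout the paper, $M$ has \emph{rank one}, which means that
some vector is not singular.

Let $U^+(x)\geq0$ be the second fundamental form of the unstable horosphere of
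$x$, and let $U^-(x)=U^+(-x)$. These operators on $x^\perp$ depend continuously on
$x$~\cite{HI}. Following~\cite{BCFT}, we denote by $\lambda(x)$ the smallest of
all their eigenvalues. This continuous function vanishes on singular vectors. The
role of the tails of the return time will be played by
\begin{equation*}
\tail_\eta(T)=\mu\{x: S_T\lambda(x)\leq\eta T\},\qquad\eta>0.
\end{equation*}
We say that $M$ has \emph{tails of order $q$} if $\tail_\eta(T)=O(T^{-(q-1)})$ for
some $\eta>0$. The shift in the exponent matches the conventions of~\cite{GM}. A
lower bound for the moments is immediate.

\begin{prop}\label{prop:lower}
There are $\eta>0$ and a Lipschitz function $f$ with zero mean such that
$\int\abs{S_Tf}^p\dd\mu\geq(\eta T)^p\tail_\eta(T)$ for all $p\geq1$ and $T>0$.
\end{prop}
\begin{proof}
Nonsingular vectors form a nonempty open set, so $\lambda\not\equiv0$ by
Lemma~\ref{lem:oseledets}. Take a nonzero Lipschitz function $g$ with
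$0\leq g\leq\lambda$. Put $2\eta=\int g\dd\mu$ and $f=g-2\eta$. Then
$S_T\lambda\leq\eta T$ implies $S_Tf\leq-\eta T$.
\end{proof}

Our first theorem shows that nothing else affects the moments.

\begin{thm}\label{thm:moments}
Suppose that $M$ has tails of order $q>1$. Let $p\geq1$ and $\beta\in(0,1]$. There
is $C$ such that, for $\norm f_{C^\beta}\leq1$, $\int f\dd\mu=0$ and $T\geq2$,
\begin{equation*}
\int\abs{S_Tf}^p\dd\mu\leq
\begin{cases}
C\max(T^{p/2},T^{p-q+1})&\text{if }q>2,\\
C\max((T\log T)^{p/2},T^{p-1})&\text{if }q=2,\\
C\max(T^{p/q},T^{p-q+1})&\text{if }q<2,\ p\neq q,\\
CT\log T&\text{if }q<2,\ p=q.
\end{cases}
\end{equation*}
When $q<2$, one also has
\begin{equation}\label{eq:weak}
\mu\{\abs{S_Tf}>s\}\leq CTs^{-q}\quad\text{for all }s>0.
\end{equation}
\end{thm}

These are the bounds of~\cite{GM}, with no loss at the critical exponents. The
hypothesis cannot be weakened: by Proposition~\ref{prop:lower}, it follows from
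the conclusion for any single $p>\max(q,2q-2)$.

\begin{cor}\label{cor:clt}
Suppose that $M$ has tails of order $q>2$, and let $f$ be H\"older with zero mean.
Then $T^{-1/2}S_Tf$ converges in law to a centered Gaussian, of some variance
$\sigma^2\geq0$. Its moments of order $p<2q-2$ converge to those of the limit.
\end{cor}

\medskip

It remains to see what the geometry says about the tails. A \emph{neutral cone} at
a point $a\in M$ is a nonempty smooth submanifold $F$ of the sphere $S_aM$, made
of singular vectors, whose normal space in $S_aM$ at each $y\in F$ is contained in
$N(y)$. We allow $F$ to be noncompact, or a point. Thus the geodesics issued from
$a$ in the directions of $F$ may spread out inside the cone that they sweep, but
they see no curvature across it.

A geodesic along which $\K$ vanishes gives a neutral cone of dimension zero. More
generally, suppose that $L$ is a complete totally geodesic immersed submanifold,
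with $0<\dim L<n$, and that every plane spanned by a tangent and a normal vector
to $L$ has zero curvature. Then the unit tangent spheres of $L$ are neutral cones.
The following is our main result.

\begin{thm}\label{thm:gap}
Let $M$ be a closed rank one manifold of nonpositive curvature.
\begin{enumerate}
\item Suppose that $M$ has no neutral cone. Then, for every continuous $f$ with
zero mean and every $\epsilon>0$, the measure of $\{\abs{S_Tf}\geq\epsilon T\}$
decays exponentially. If $f$ is H\"older, then $T^{-1/2}S_Tf$ converges to a
Gaussian, in law and with all its moments.
\item Suppose that $M$ has a neutral cone. Then, for every $\eta>0$, there is
$c>0$ such that $\tail_\eta(T)\geq cT^{-(5n-3)}$ for large $T$. Hence some
Lipschitz function $f$ with zero mean satisfies
$\int\abs{S_Tf}^p\dd\mu\geq c_pT^{p-5n+3}$ for all $p\geq1$ and all large $T$.
\end{enumerate}
\end{thm}

There is therefore a gap in the possible behaviours. If the moments of order $10n$
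of all Lipschitz observables with zero mean are $O(T^{5n})$, then the moments of
all orders have Gaussian size and large deviations are exponential. In particular,
stretched exponential tails, which are common among Young towers, never occur
here.

The first alternative can often be recognized on the curvature tensor. The planes
of zero curvature at a point form an algebraic subset of a Grassmannian of
dimension $2n-4$.

\begin{cor}\label{cor:planes}
Suppose that, at each point of $M$, the set of planes of zero curvature has
dimension less than $n-2$. Then the conclusions of Theorem~\ref{thm:gap}(1) hold.
This applies to every closed $3$-manifold with nonpositive sectional curvature and
negative Ricci curvature.
\end{cor}
\begin{proof}
Let $F$ be a neutral cone. If $F$ is open in $S_aM$, the planes of zero curvature
cover an open set of directions, so they form a set of dimension at least $n-2$.
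(This also shows that the hypothesis implies rank one.) Otherwise, the unit normal
bundle of $F$ in $S_aM$ has dimension $n-2$, and $(y,e)\mapsto y\wedge e$ maps it
to planes of zero curvature. This map is an immersion, because the rotation
$(\dot y,\dot e)=(e,-y)$ is not tangent to the normal bundle. Both cases are
excluded.

For $n=3$, the planes of zero curvature form a projective subspace of
$\mathbb P(\Lambda^2T_aM)$. If it contains a line, then all the planes through
some vector have zero curvature, and the Ricci curvature of that vector vanishes.
\end{proof}

The number $n-2$ is optimal, since it is attained on a surface with a flat
cylinder, and by a piece isometric to the product of a hyperbolic manifold and a
circle. For an example of the first alternative, double a finite volume hyperbolic
manifold along its cusps, with a metric $\dd y^2+w(y)^2g_{\mathrm{flat}}$ on the
necks, where $w$ is even and $w''>0$. This is Heintze's construction,
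see~\cite{BCFT}. For $n\geq3$ the fundamental group contains $\Z^2$, so that no
metric has an Anosov geodesic flow. The singular vectors are those tangent to
$\{y=0\}$, and $\partial_y$ never belongs to $N(x)$. Hence there is no neutral
cone.

\begin{rmk}
Pesin~\cite{Pes} initiated the ergodic theory of the Liouville measure in
nonpositive curvature. Its ergodicity was proved very recently for analytic
metrics by Liu and Liu~\cite{LL}, and for surfaces by Rodriguez Hertz, Rodriguez
Hertz and Wu~\cite{RRW}, who announce the higher dimensional case. We do not use
these results. The closest limit theorems are those of Lima, Matheus and
Melbourne. They obtain polynomial mixing and the central limit theorem for certain
surfaces with a degenerate closed geodesic~\cite{LMM1}, and a limit theorem with
normalization $(T\log T)^{1/2}$ for certain surfaces with a flat
cylinder~\cite{LMM2}. Burns, Climenhaga, Fisher and Thompson~\cite{BCFT} prove
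uniqueness of equilibrium states in any dimension under a pressure gap. We know of
no earlier central limit theorem for the Liouville measure on a non-Anosov rank
one manifold of dimension $n\geq3$. For expanding and partially hyperbolic maps,
the idea that large deviations control return times is developed
in~\cite{AFLV,AMM}.
\end{rmk}

\begin{rmk}
Several questions are left open. When there is a neutral cone, we prove no upper
bound on $\tail_\eta$. We expect that the flat cylinder is essentially the worst
case, so that every rank one manifold has tails of every order $q<2$, but we have
not been able to show this. We do not characterize the functions for which
$\sigma=0$. Finally, we treat ergodic integrals only, and not the nonlinear
functionals also considered in~\cite{GM}.
\end{rmk}

\medskip

No Markov structure is built. For Theorem~\ref{thm:moments}, we write the visual
measure at any point as an approximate mixture of translates of one reference
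measure, in the spirit of Connell and Muchnik~\cite{CM}, using hyperbolic times as
in~\cite{ABV}. This makes two consecutive pieces of an orbit almost independent,
and the classical doubling argument for weakly dependent sums (see~\cite{Ibr})
gives all the moments. For Theorem~\ref{thm:gap}, subexponential tails produce a
singular measure that satisfies the entropy formula. Its support is invariant in
the strong stable and strong unstable directions. The sum of these directions
contains vertical vectors, and this yields a neutral cone.
Section~\ref{sec:prelim} collects the geometric estimates and the results that we
quote. The two theorems are proved in Sections~\ref{sec:moments}
and~\ref{sec:gap}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Spheres}

Write $M=\tM/\Gamma$, with $\tM$ simply connected. We use the Sasaki distance on
unit tangent bundles. The distance between two geodesics of $\tM$ is a convex
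function. Hence, if two segments of length at least $1$ have endpoints within
$\delta\leq1$ of each other, then their tangent vectors stay within $C\delta$,
where $C$ does not depend on the lengths.

For $a\neq m$ in $\tM$, let $v_a(m)$ and $U_a(m)$ be the gradient and the Hessian
of $d(a,\cdot)$ at $m$. Let $A(a,m)$ be the volume density in polar coordinates:
$\dd m=A(a,m)\dd\xi\dd t$ for $m=\gamma_\xi(t)$, $\xi\in S_a\tM$. Along a geodesic
issued from $a$, one has $U_a'+U_a^2=\K$ and $(\log A)'=\tr U_a$. A normal Jacobi
field vanishing at $a$ satisfies $J'=U_aJ$. For $d(a,m)\geq1$, Riccati comparison
gives on $v_a(m)^\perp$
\begin{equation}\label{eq:U}
1/d(a,m)\leq U_a(m)\leq C,\qquad U_a(m)\geq U^+(v_a(m))\geq\lambda(v_a(m)).
\end{equation}
Suppose that $m$ is interior to a segment $[a,z]$. The Wronskian of the Jacobi
tensors vanishing at $a$ and at $z$ is constant. Computing its determinant at $a$,
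$m$ and $z$ shows that $A$ is symmetric and that
\begin{equation}\label{eq:factor}
A(a,z)=A(a,m)A(z,m)\det(U_a(m)+U_z(m)),
\end{equation}
the determinant being taken on the normal space. If $a'\in[a,m]$, then
$D=U_{a'}-U_a$ solves $D'=-U_{a'}D-DU_a$. Therefore, for $d(a',m)\geq1$,
\begin{equation}\label{eq:forget}
\norm{U_{a'}(m)-U_a(m)}\leq C\exp\Bigl(-\int_{[a',m]}\lambda\Bigr).
\end{equation}

\begin{lem}\label{lem:lip}
On the set $1\leq d(a,m)\leq t$, the derivatives of $U_a(m)$ and of $\log A(a,m)$
in both variables are bounded by $Ct$ and $Ct^2$ respectively. Moreover, if $J$ is
a normal Jacobi field along a geodesic issued from $a$, with $J(0)=0$, then for
$t\geq1$
\begin{equation}\label{eq:dA}
\abs{\partial_{J(t)}\log A(a,\cdot)}\leq C\int_0^t(1+t-s)\abs{J(s)}\dd s.
\end{equation}
\end{lem}
\begin{proof}
Consider a family of unit speed geodesics $\gamma_\sigma$, with variation field
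$J$. Put $U(s)=U_{\gamma_\sigma(0)}(\gamma_\sigma(s))$ and $V=\nabla_\sigma U$.
Differentiating the Riccati equation gives
\begin{equation*}
V'=-UV-VU+\nabla_\sigma\K+[R(\dot\gamma,J),U].
\end{equation*}
Since $0\leq U\leq C$ for $s\geq1$, the Hilbert--Schmidt norm satisfies
$\abs V'\leq C(\abs J+\abs{J'})$ there. By compactness,
$\abs{V(1)}\leq C(\abs{J(0)}+\abs{J'(0)})$. On $[0,t]$, convexity bounds
$\abs J+\abs{J'}$ by $C(\abs{J(0)}+\abs{J(t)})$. As $U'$ is bounded, the estimate
for $U_a(m)$ follows. If $J(0)=0$, we get $\abs{V(s)}\leq C\int_0^s\abs J$, and
integrating $\tr V$ gives~\eqref{eq:dA}. The bound $Ct^2$ follows
from~\eqref{eq:dA} and the symmetry of $A$.
\end{proof}

\subsection{Hyperbolic times}\label{subsec:times}

Fix a small $\eta>0$. As $\lambda$ is continuous, there are $r_0>0$ and a nonzero
Lipschitz function $\lambda_0\geq0$ such that $\lambda_0(-x)=\lambda_0(x)$,
\begin{equation*}
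\lambda_0\geq\lambda-\eta/2,\qquad\text{and}\qquad
\lambda(y)\geq\lambda_0(x)\ \text{ whenever }d(x,y)\leq r_0.
\end{equation*}
Let $\kappa\in(0,\eta/4]$ be a constant, to be chosen in
Section~\ref{sec:moments}. Let $T$ be large, and put $\ell=(\log T)^2$. We call a
quantity \emph{negligible} if it is $O(T^Ce^{-c\ell})$ for some constants $C,c>0$.
It is then smaller than any power of $T$. A vector $x$ is \emph{$B$-good} if
\begin{equation*}
\int_{-s}^0\lambda_0(\phi_ux)\dd u\geq\kappa s-B\qquad\text{for }0\leq s\leq\ell.
\end{equation*}

\begin{lem}\label{lem:contract}
There is $r\in(0,1)$, independent of $B$, with the following property. Suppose
that $t=d(a,m)\in[\ell+2,10T]$, that $v_a(m)$ is $B$-good and that
$d(m,m')\leq r$. Then the geodesics $\gamma$ and $\gamma'$ issued from $a$ through
$m$ and $m'$ satisfy
\begin{equation*}
d(\dot\gamma(s),\dot\gamma'(s))\leq C_Be^{-\kappa\min(t-s,\ell)}
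\qquad\text{for }0\leq s\leq t.
\end{equation*}
Moreover $C_B^{-1}\leq A(a,m')/A(a,m)\leq C_B$, and $v_a(m')$ is $C_B$-good.
\end{lem}
\begin{proof}
Pushing the segment $[m,\gamma'(t)]$ radially to the sphere of radius $t$, we get
a curve of length at most $Cr$. Its radial projections on smaller spheres are
shorter. If $r$ is small, the outer normals along the projection on the sphere of
radius $s\geq1$ are within $r_0$ of $\dot\gamma(s)$. By~\eqref{eq:U}, the Jacobi
fields of this family of rays satisfy $\abs J'\geq\lambda_0(\dot\gamma)\abs J$ on
$[1,t]$. Hence $\abs{J(s)}\leq e^{B-\kappa\min(t-s,\ell)}\abs{J(t)}$. This proves
the first claim. The second follows from~\eqref{eq:dA}, since $T^2e^{-\kappa\ell}$
is bounded. The third follows from the first, as $\lambda_0$ is Lipschitz.
\end{proof}

\begin{lem}\label{lem:bend}
For all $c_0,\rho>0$, there is $\theta>0$ with the following property. Suppose
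that $d(a,m)\geq2$, $d(m,z)\geq2$ and $\lambda_0(v_a(m))\geq c_0$, and that the
angle between $v_a(m)$ and $-v_z(m)$ is at most $\theta$. Then $[a,z]$ crosses the
sphere of center $a$ through $m$ at distance at most $\rho$ from $m$.
\end{lem}
\begin{proof}
Restrict $d(z,\cdot)$ to this sphere. Its gradient at $m$ has norm at most
$\theta$, and its Hessian is the restriction of $U_z-\langle v_z,v_a\rangle U_a$.
This is at least $c_0/2$ on a ball of fixed radius around $m$. For small $\theta$,
there is therefore a critical point within $C\theta/c_0$ of $m$. At this point
$v_z=-v_a$, so it lies on $[a,z]$.
\end{proof}

We also need the continuous form of the Pliss lemma.

\begin{lem}\label{lem:pliss}
If $S_t\lambda(x)>\eta t$, then $\phi_sx$ is $0$-good for a set of $s\in[\ell,t]$
of measure at least $\theta_0t-\ell$, where $\theta_0=\kappa/\max\lambda_0$.
\end{lem}
\begin{proof}
Let $G(s)=S_s\lambda_0(x)-\kappa s$, so that $G(t)\geq\kappa t$. The running
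maximum of $G$ grows at speed at most $\max\lambda_0$, and only at times when it
equals $G$. These times have measure at least $\theta_0t$. Those that exceed
$\ell$ give $0$-good vectors.
\end{proof}

\subsection{Invariant measures}

A tangent vector to $SM$ at $x$, orthogonal to the flow, is a pair
$(J(0),J'(0))\in x^\perp\times x^\perp$. The pairs $(0,w)$ are tangent to the
fiber. Write $N(x)^\perp$ for the orthogonal complement of $N(x)$ in $x^\perp$,
and put
\begin{equation*}
E^\pm(x)=\{(w,\pm U^\pm(x)w): w\in N(x)^\perp\}.
\end{equation*}
These spaces are invariant under $D\phi_t$. The graph of $U^+$ consists of the
Jacobi fields that are bounded in the past. By convexity of $\abs J^2$, the kernel
of $U^+$ consists of those that are parallel on $(-\infty,0]$. The same holds for
$U^-$ in the future. So $\ker(U^++U^-)=N(x)$, and for \emph{every} $x$
\begin{equation}\label{eq:sum}
E^+(x)\oplus E^-(x)=N(x)^\perp\times N(x)^\perp.
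\end{equation}

\begin{lem}\label{lem:oseledets}
Let $\nu$ be an invariant probability measure. Almost everywhere,
$\ker U^\pm=N$, and $E^+$ and $E^-$ are the Oseledets spaces of the positive and
of the negative exponents. The integral of the sum of the positive exponents is
$\int\tr U^+\dd\nu$.
\end{lem}
\begin{proof}
The space of normal Jacobi fields that are parallel on $(-\infty,t]$ decreases
with $t$. The law of its dimension does not depend on $t$, so it equals $N(x)$
almost surely. The smallest eigenvalue of $U^+$ on $N^\perp$ is then positive
almost everywhere, and so is its Birkhoff average. Hence the exponents on $E^+$
are positive. Their sum is the Birkhoff average of $\tr U^+$. The argument for
$E^-$ is symmetric, and vectors of $N\times N$ grow at most linearly.
\end{proof}

Ruelle's inequality thus reads $h_\nu(\phi_1)\leq\int\tr U^+\dd\nu$. We say that
$\nu$ satisfies the \emph{entropy formula} if there is equality. As the exponents
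sum to zero, the following theorem then applies both to $\phi_1$ and to
$\phi_{-1}$.

\begin{thm}[{\cite[Theorem~A and Corollary~6.1.4]{LY}}]\label{thm:LY}
Let $\nu$ be an invariant probability measure for a $C^2$ diffeomorphism of a
closed manifold, with a positive exponent almost everywhere. If its entropy is the
integral of the sum of its positive exponents, then its conditional measures on
unstable manifolds have positive densities.
\end{thm}

In particular, the support of $\nu$ contains the global unstable manifold of
almost every point $x$. This is the immersed submanifold of the points whose
backward orbit approaches that of $x$ exponentially fast.

The last tool combines Bony's invariance theorem~\cite[Th\'eor\`eme~2.1]{Bon} and
Sussmann's orbit theorem~\cite{Sus}.

\begin{thm}\label{thm:bony}
Let $Z$ be a closed subset of a manifold, and let $\mathcal Y$ be a family of
smooth vector fields. Assume that $Yg(x)=0$ for all $Y\in\mathcal Y$ whenever the
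restriction to $Z$ of a smooth function $g$ has a local maximum at $x$. Then $Z$
is a union of orbits of $\mathcal Y$. Each orbit is a smooth immersed submanifold,
to which the fields of $\mathcal Y$ are tangent.
\end{thm}

\section{Moment bounds}\label{sec:moments}

In this section, $\tail_\eta(t)=O(t^{-\alpha})$ with $\alpha=q-1>0$. Decreasing
$\eta$ if needed, we use the notation of Paragraph~\ref{subsec:times}. The
function $f$ has zero mean and $\norm f_{C^\beta}\leq1$. The dynamics enters only
through the next statement.

\begin{prop}\label{prop:cut}
Let $T$ be large and let $T_1,T_2\in[0,T]$. One can define, on one probability
space, a vector $x$ of law $\mu$ and two mutually independent variables $Z_1,Z_2$
with the laws of $S_{T_1}f$ and $S_{T_2}f$, in such a way that
\begin{equation*}
\Delta=\abs{S_{T_1}f(x)-Z_1}+\abs{S_{T_2}f(\phi_{T_1}x)-Z_2}
\end{equation*}
satisfies $\Pbb(\Delta>t)\leq Ct^{-\alpha}+Ce^{-ct/\ell}$ for all $t>0$.
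\end{prop}

We first choose a reference law. The forward Birkhoff average of $\lambda_0$ is
positive at $\mu$-almost every point of $\{\lambda_0>0\}$. By Fubini's theorem, we
can therefore find $\kappa\leq\eta/4$, a number $B$ and a vector
$\omega_0\in S_{o_0}\tM$, with $\lambda_0(\omega_0)>0$, such that every
neighbourhood of $\omega_0$ in $S_{o_0}\tM$ meets
\begin{equation*}
\{\omega: S_s\lambda_0(\omega)\geq\kappa s-B+1\text{ for all }s\geq0\}
\end{equation*}
in a set of positive measure. Put $c_0=\lambda_0(\omega_0)/2$. Choose $\theta$ so
small that $\lambda_0\geq c_0$ within angle $\theta$ of $\omega_0$, and that
Lemma~\ref{lem:bend} applies to angles $2\theta$ with $\rho=r/2$. Let
$\psi:S_{o_0}\tM\to[0,1]$ be Lipschitz, equal to $1$ near $\omega_0$ and supported
within angle $\theta$ of it. Define
\begin{equation*}
h(\omega)=\psi(\omega)\cdot
\min\Bigl(1,\bigl(B+\min_{s\leq\ell}(S_s\lambda_0(\omega)-\kappa s)\bigr)_+\Bigr).
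\end{equation*}
Then $\int h\dd\omega$ is bounded below independently of $T$. If $h(\omega)>0$,
then $-\omega$ is $B$-good. Moreover
\begin{equation}\label{eq:h}
\abs{h(\omega)-h(\omega')}\leq C\ell\,d(\gamma_\omega(\ell),\gamma_{\omega'}(\ell)).
\end{equation}
For $o\in\Gamma o_0$, let $\omega_o$ and $h_o$ be the translates of $\omega_0$ and
$h$.

Fix $a\in\tM$. Call $o\in\Gamma o_0$ \emph{admissible} if
$\ell+2\leq d(a,o)\leq3T$, the angle between $v_a(o)$ and $\omega_o$ is at most
$\theta$, and $v_a(o)$ is $B'$-good. The constant $B'$ is given by the next lemma.
We write $\gamma^o$ for the geodesic issued from $a$ through $o$.

\begin{lem}\label{lem:many}
There are constants $s_0$ and $B'$ such that the following holds. If
$t=d(a,m)\in[\ell+2,2T]$ and $v_a(m)$ is $0$-good, then some admissible $o$
satisfies $t\leq d(a,o)\leq t+s_0$ and $d(\gamma^o(t),m)\leq r/2$.
\end{lem}
\begin{proof}
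Let $\delta>0$ be small. The flow is topologically transitive~\cite{Bal}. By
compactness, there is $s_0$ such that every vector of $S\tM$ is within $\delta$ of
a vector $x'$ for which $d(\phi_sx',\omega_o)\leq\delta$, for some
$s\in[3,s_0-1]$ and some $o\in\Gamma o_0$. Apply this to $v_a(m)$. The segment
$[m,o]$ is $C\delta$-close to $\gamma_{x'}([0,s])$, so its initial direction is
within $C\delta$ of $v_a(m)$. Since $v_a(m)$ is $0$-good,
$\lambda_0(v_a(m))\geq\kappa$. By Lemma~\ref{lem:bend}, $d(\gamma^o(t),m)$ tends
to $0$ with $\delta$, uniformly in all the data. Comparing $[\gamma^o(t),o]$ with
$\gamma_{x'}([0,s])$, the same holds for the angle between $v_a(o)$ and
$\omega_o$. Fix $\delta$ so that these quantities are at most $r/2$ and $\theta$.
By Lemma~\ref{lem:contract}, $\dot\gamma^o(t)$ is $C$-good. Hence $v_a(o)$ is
$B'$-good for $B'=C+\kappa s_0$.
\end{proof}

Let $o$ be admissible. For $\xi\in S_a\tM$, let $z=\gamma_\xi(5T)$, and let
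$\Theta_o(\xi)=-v_z(o)$ be the direction from $o$ to $z$. As balls are convex,
$\Theta_o:S_a\tM\to S_o\tM$ is a diffeomorphism. Its Jacobian is
\begin{equation*}
D_o(\xi)=\langle v_a(z),v_o(z)\rangle\,\frac{A(a,z)}{A(o,z)}.
\end{equation*}
The reference law seen from $a$ is, up to a constant factor, the density
\begin{equation}\label{eq:W}
W_o(\xi)=\frac{h_o(\Theta_o\xi)D_o(\xi)}{A(a,o)},\qquad\text{which satisfies}\quad
\int W_o\dd\xi\geq\frac c{A(a,o)}.
\end{equation}
We show that it is bounded, and that it hardly depends on the remote future.

\begin{lem}\label{lem:W}
Let $o$ be admissible and put $t=d(a,o)$. Then $W_o\leq C$, and $W_o(\xi)>0$
implies $d(\gamma_\xi(t),o)\leq r/2$. If the distance between $\gamma_\xi(t+\ell)$
and $\gamma_{\xi'}(t+\ell)$ is negligible, then so is $W_o(\xi)-W_o(\xi')$.
\end{lem}
\begin{proof}
Assume that $W_o(\xi)>0$. Lemma~\ref{lem:bend}, applied at $o$, gives
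$d(\gamma_\xi(t),o)\leq r/2$. The vector $v_z(o)$ is $B$-good, so
$-\dot\gamma_\xi(t)$ is $C$-good by Lemma~\ref{lem:contract}. If $\xi'$ is as in
the statement, then $\gamma_\xi$ and $\gamma_{\xi'}$ are at negligible distance on
$[0,t+\ell]$. Thus both $\zeta=\xi$ and $\zeta=\xi'$ satisfy
\begin{equation}\label{eq:star}
d(\gamma_\zeta(t),o)\leq r,\qquad-\dot\gamma_\zeta(t)\text{ is $C$-good}.
\end{equation}
Take any $\zeta$ with this property. Put $m_0=\gamma_\zeta(t)$,
$m=\gamma_\zeta(t+\ell)$ and $z=\gamma_\zeta(5T)$. By~\eqref{eq:factor} and two
applications of Lemma~\ref{lem:contract},
\begin{equation*}
A(a,z)\leq CA(a,m_0)A(z,m_0)\leq CA(a,o)A(z,o).
\end{equation*}
So $D_o(\zeta)\leq CA(a,o)$, which bounds $W_o$.

By Lemma~\ref{lem:contract} with center $z$, the segment $[o,z]$ contains a point
$\tilde m$ at negligible distance from $m$, and the angle at $z$ is negligible.
Let $\theta_1=\kappa/(4\max\lambda_0)$. The segment also contains a point
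$\tilde a$ at negligible distance from $a'=\gamma_\zeta(t+\theta_1\ell)$.
By~\eqref{eq:star}, the integrals of $\lambda$ over $[a',m]$ and
$[\tilde a,\tilde m]$ are at least $\kappa\ell/2$. Using~\eqref{eq:forget} and
Lemma~\ref{lem:lip}, we see that the successive differences in the list
\begin{equation*}
U_a(m),\quad U_{a'}(m),\quad U_{\tilde a}(\tilde m),\quad U_o(\tilde m)
\end{equation*}
are negligible. So is $U_z(m)-U_z(\tilde m)$. By~\eqref{eq:factor},
\begin{equation*}
\frac{A(a,z)}{A(o,z)}=\frac{A(a,m)}{A(o,\tilde m)}\cdot
\frac{A(z,m)}{A(z,\tilde m)}\cdot
\frac{\det(U_a(m)+U_z(m))}{\det(U_o(\tilde m)+U_z(\tilde m))}.
\end{equation*}
The determinants are at least $T^{-C}$ by~\eqref{eq:U}. With Lemma~\ref{lem:lip},
we conclude that $D_o(\zeta)=A(a,m)/A(o,m)$ up to a negligible relative error.
Together with~\eqref{eq:h}, this shows that $W_o(\zeta)$ differs negligibly from
\begin{equation*}
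h_o(-v_m(o))\,\frac{A(a,m)}{A(a,o)A(o,m)}.
\end{equation*}
This expression depends on $\zeta$ only through $m$. The fraction is bounded, and
its logarithm is $CT^2$-Lipschitz in $m$. The first factor is $C\ell$-Lipschitz in
$m$. The last claim follows when $W_o(\xi)>0$, hence always by symmetry.
\end{proof}

We now subtract these densities from the visual measure, one generation at a time.
Let $t_1,\dots,t_{k_0}\in[4\ell,2T]$ satisfy $t_{j+1}-t_j\geq4\ell$. Let $O_j$ be
the set of admissible $o$ with $t_j\leq d(a,o)\leq t_j+s_0$. Put
\begin{equation*}
w_j=c_1\sum_{o\in O_j}W_o,\qquad\rho_k=\prod_{j\leq k}(1-w_j).
\end{equation*}
For a given $\xi$, only a bounded number of terms of the sum are nonzero, so we
can fix $c_1>0$ such that $w_j\leq1/2$. For $o\in O_j$, the set
\begin{equation*}
B_o=\{\xi: d(\gamma_\xi(t_j),\gamma^o(t_j))\leq r\}
\end{equation*}
contains $\{W_o>0\}$. The vector $\dot\gamma^o(t_j)$ is $C$-good. By
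Lemma~\ref{lem:contract}, the measure of $B_o$ is at most $C/A(a,o)$, and the
geodesics of $B_o$ are at negligible distance from each other up to time
$t_j-\ell\geq t_{j-1}+s_0+\ell$. By Lemma~\ref{lem:W},
\begin{equation}\label{eq:const}
\text{the oscillation of $\log\rho_{j-1}$ on $B_o$ is negligible.}
\end{equation}

Let $G_j$ be the set of points $m$ such that $d(a,m)=t_j$ and $v_a(m)$ is
$0$-good. Let $n_k(\xi)$ be the number of $j\leq k$ with $\gamma_\xi(t_j)\in G_j$.

\begin{lem}\label{lem:decay}
There is a constant $c_2>0$ such that the mean of $\rho_ke^{c_2n_k}$ over $S_a\tM$
is at most $1$, for every $k\leq k_0$.
\end{lem}
\begin{proof}
Let $g_j(\xi)=(1-2d(\gamma_\xi(t_j),G_j)/r)_+$, with $g_j=0$ if $G_j$ is empty.
For $c_2\leq1$, put $F_k=\rho_k\exp(c_2\sum_{j\leq k}g_j)\geq\rho_ke^{c_2n_k}$. By
Lemma~\ref{lem:many}, the sets $B_o$ with $o\in O_j$ cover $\{g_j>0\}$. On each of
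them, $F_{j-1}$ varies by a factor at most $2$, by~\eqref{eq:const} and the
definition of the $g_i$. Comparing the measure of $B_o$ with~\eqref{eq:W}, we get
\begin{equation*}
\int F_{j-1}g_j\dd\xi\leq\sum_{o\in O_j}\int_{B_o}F_{j-1}\dd\xi
\leq C\int F_{j-1}w_j\dd\xi.
\end{equation*}
Since $F_j\leq F_{j-1}(1-w_j+2c_2g_j)$, the integrals of the $F_j$ do not increase
if $2c_2C\leq1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cut}]
Let $x$ have law $\mu$, and lift it to $\xi\in S_a\tM$ with $a$ in a fundamental
domain. Let $H=10/\theta_0$ and $k_0=\lfloor T/(H\ell)\rfloor$. Choose the times
$t_j$ independently of each other and of $x$, with $t_j-T_1$ uniform in
$[(j-1)H\ell+4\ell,jH\ell]$.

Suppose that $S_{kH\ell}\lambda(\phi_{T_1}x)>\eta kH\ell$. By
Lemma~\ref{lem:pliss}, conditionally on $x$, the number $n_k$ is a sum of
independent Bernoulli variables of total mean at least $\theta_0k/2$. The
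conditional expectation of $e^{-c_2n_k}$ is then at most $e^{-ck}$.
Lemma~\ref{lem:decay}, the Cauchy--Schwarz inequality and $\rho_k\leq1$ give
\begin{equation}\label{eq:rho}
\E\rho_k\leq\tail_\eta(kH\ell)+e^{-ck/2}.
\end{equation}

Given $x$ and the times, select the point $o\in O_j$ with probability
$c_1\rho_{j-1}(\xi)W_o(\xi)$, and put $\tau=jH\ell$ in this case. With the
remaining probability $\rho_{k_0}(\xi)$, select nothing and put $\tau=\infty$.
Then $\Pbb(\tau>kH\ell)=\E\rho_k$. Conditionally on $a$, the times and $o$, the
density of $\xi$ is proportional to $\rho_{j-1}W_o$. By~\eqref{eq:const}, the
conditional law of $\Theta_o\xi$ is at negligible total variation distance from
the normalization of $h_o\dd\omega$. The projection of the latter measure to $SM$
does not depend on $o$. We can thus define a vector $\omega\in SM$ with this fixed
law, independent of $a$, the times and the outcome of the selection, which equals
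the projection of $\Theta_o\xi$ whenever $\tau<\infty$, outside an event of
negligible probability. On that event, reset $\tau=\infty$. By~\eqref{eq:rho},
\begin{equation}\label{eq:tau}
\Pbb(\tau>t)\leq Ct^{-\alpha}+Ce^{-ct/\ell}\qquad\text{for }0<t\leq T.
\end{equation}

Put $Y_1=\int_0^{T_1}f(\dot\gamma^o(s))\dd s$ if $o$ was selected, and $Y_1=0$ if
nothing was. Put $Y_2=S_{T_2}f(\omega)$. These two variables are independent.
Suppose that $\tau<\infty$. On $[0,T_1]$, the geodesics $\gamma_\xi$ and
$\gamma^o$ are at negligible distance. Lemma~\ref{lem:contract} with center
$\gamma_\xi(5T)$ gives a time $t_*$ with $\abs{t_*-T_1}\leq\tau+C$ and
\begin{equation*}
d(\phi_{t_*+s}x,\phi_s\omega)\leq Ce^{-\kappa\min(s,\ell)}
\qquad\text{for }0\leq s\leq T.
\end{equation*}
As $f$ is H\"older and bounded, we obtain in all cases
\begin{equation*}
\abs{S_{T_1}f(x)-Y_1}+\abs{S_{T_2}f(\phi_{T_1}x)-Y_2}\leq C\min(\tau,T).
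\end{equation*}
Finally, using independent auxiliary randomness, draw $Z_1$ from the conditional
law of $S_{T_1}f(x)$ given $Y_1$, and $Z_2$ from the conditional law of
$S_{T_2}f(\phi_{T_1}x)$ given $Y_2$. These variables are independent and have the
required laws. The differences $\abs{Z_i-Y_i}$ have the same laws as the two terms
above, so~\eqref{eq:tau} concludes the proof.
\end{proof}

Put $m_p(T)=\norm{S_Tf}_{L^p}$. Since $\Delta\leq4T$, Proposition~\ref{prop:cut}
gives
\begin{equation*}
\norm\Delta_{L^p}\leq CT^{1-\alpha/p}\ \text{ if }p>\alpha,\qquad
\norm\Delta_{L^p}\leq C\ell\ \text{ if }1\leq p\leq\alpha.
\end{equation*}
Take $T_1=T_2=T$. The $Z_i$ are centered and independent, whence
\begin{equation}\label{eq:rec2}
m_2(2T)\leq\sqrt2\,m_2(T)+\norm\Delta_{L^2}.
\end{equation}
For $p>2$, one has
$\abs{u+v}^p\leq\abs u^p+\abs v^p+C(\abs u^{p-1}\abs v+\abs u\abs v^{p-1})$. So
$\E\abs{Z_1+Z_2}^p\leq2m_p^p+Cm_2m_p^{p-1}$, and
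\begin{equation}\label{eq:recp}
m_p(2T)\leq2^{1/p}m_p(T)+Cm_2(T)+\norm\Delta_{L^p}.
\end{equation}
We iterate these inequalities from a bounded range of $T$, where $m_p(T)\leq T$.

\subsection{The case \texorpdfstring{$q>2$}{q>2}}

Here $\norm\Delta_{L^2}\leq CT^{1/2-c}$ for some $c>0$, and~\eqref{eq:rec2} gives
$m_2(T)\leq CT^{1/2}$. This settles the case $p\leq2$. For $p>2$, the last two
terms of~\eqref{eq:recp} are $O(T^b)$, with $b=\max(1/2,1-\alpha/p)$. Since
$b>1/p$, we get $m_p(T)\leq CT^b$, as claimed.

Let us also prove Corollary~\ref{cor:clt}. By Proposition~\ref{prop:cut}, the
variance $V(T)=m_2(T)^2$ satisfies
$\abs{V(T_1+T_2)-V(T_1)-V(T_2)}\leq CT^{1-c}$ for $T_1,T_2\leq T$. Hence
$\lim_k2^{-k}V(2^kT)$ exists and equals $V(T)+O(T^{1-c})$. This limit is an
additive nonnegative function of $T$, so it has the form $\sigma^2T$.

Write $T=2^kL$ with $L$ comparable to $T^{1/2}$. For centered laws, the square of
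the Wasserstein distance $\mathcal W_2$ is subadditive under convolution. Cutting
all the blocks in half $k$ times, we find that the $\mathcal W_2$ distance between
$S_Tf$ and a sum of $2^k$ independent copies of $S_Lf$ is at most
\begin{equation*}
C\sum_{j=1}^k2^{(k-j)/2}(2^jL)^{1/2-c}\leq CT^{1/2}L^{-c}.
\end{equation*}
The variables $L^{-1/2}S_Lf$ are bounded in $L^{2q-2}$, and their variances tend
to $\sigma^2$. Lyapunov's central limit theorem gives the convergence in law. The
same bound in $L^{2q-2}$ gives the convergence of lower moments.\qed

\subsection{The case \texorpdfstring{$q<2$}{q<2}}

Now $1-\alpha/2>1/2$, so~\eqref{eq:rec2} gives $m_2(T)^2\leq CT^{2-\alpha}$. It is
enough to prove~\eqref{eq:weak}, as the other bounds follow from it and from
$\abs{S_Tf}\leq T$ by integration. We may assume that $T^{1/q}\leq s\leq T$ and
that $T$ is large.

Divide $[0,T]$ into $k=\lceil T/s\rceil$ equal blocks. Define the distance between
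two laws as the infimum of $\E\min(\abs{X-X'},s)$ over their couplings. It does
not increase when both laws are convolved with a third one. By
Proposition~\ref{prop:cut}, detaching one block costs at most
$\E\min(\Delta,s)\leq C(\ell+s^{1-\alpha})\leq Cs^{1-\alpha}$. So $S_Tf$ is at
distance at most $Cks^{1-\alpha}$ from a sum of $k$ independent centered
variables, each of variance at most $Cs^{2-\alpha}$. The inequalities of Markov
and Chebyshev yield $\mu\{\abs{S_Tf}>s\}\leq Cks^{-\alpha}\leq CTs^{-q}$.\qed

\subsection{The case \texorpdfstring{$q=2$}{q=2}}

A first use of~\eqref{eq:rec2} gives $m_2(T)\leq CT^{1/2}\log T$.
Then~\eqref{eq:recp} gives $m_p(T)\leq CT^{1-1/p}$ for $p>2$, which is the
required bound. To improve the second moment, write $X_1=S_Tf(x)$ and
$X_2=S_Tf(\phi_Tx)$. As $\E(Z_1Z_2)=0$,
\begin{equation*}
\E(X_1X_2)=\E((X_1-Z_1)X_2)+\E(Z_1(X_2-Z_2))
\leq2m_3(T)\norm\Delta_{L^{3/2}}\leq CT.
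\end{equation*}
Thus $m_2(2T)^2\leq2m_2(T)^2+CT$, and $m_2(T)^2\leq CT\log T$. This also covers
$p<2$.\qed

\section{The gap theorem}\label{sec:gap}

\subsection{The case with a neutral cone}

Let $F$ be a neutral cone, lifted to $a\in\tM$. We may take for $F$ a small closed
disc around one of its points $y_0$. Let $F_t=\{\gamma_y(t):y\in F\}$, a
submanifold of the sphere of center $a$ and radius $t$. If $e$ is normal to $F$ at
$y$, with parallel extension $e(t)$, then $te(t)$ is a Jacobi field, and
$\langle J(t),e(t)\rangle$ is affine for every Jacobi field $J$. Hence the vectors
$e(t)$ form the normal space of $F_t$ in the sphere, and $U_a=1/t$ on this space.

Let $\xi\in S_a\tM$ be within angle $\delta$ of $y_0$. For $t\geq1$, let $u(t)$ be
the distance from $\gamma_\xi(t)$ to $F_t$, measured inside the sphere. A nearest
point $\gamma_y(t)$ has $y$ within angle $u(t)/t$ of $\xi$. So $y$ is interior to
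$F$ as long as $\delta$ and $u(t)/t$ are small. A minimizing curve then leaves
$F_t$ orthogonally. By Lemma~\ref{lem:lip}, its unit tangent $e$ satisfies
$\langle U_ae,e\rangle\leq1/t+Ctu(t)$ along the whole curve. Pushing this curve
radially, we get for the upper right derivative
\begin{equation*}
u'\leq u/t+Ctu^2,\qquad\text{that is,}\qquad(u/t)'\leq Ct^2(u/t)^2.
\end{equation*}
Also $u(1)\leq C\delta$. If $\delta=cT^{-3}$ with $c$ small, it follows that
$u(t)\leq T^{-2}$ for $1\leq t\leq T+2$.

Let $Q$ be the set of points $\gamma_\xi(t)$, with $\xi$ as above and
$T+1\leq t\leq T+2$. Then $\int_QA(a,m)^{-1}\dd m\geq cT^{-3(n-1)}$. By
Lemma~\ref{lem:lip}, the same bound holds, with another $c$, for every $a'$ within
$T^{-2}$ of $a$. So the directions at $a'$ that point to $Q$ have measure at least
$cT^{-3(n-1)}$. By convexity, the corresponding orbits stay within $CT^{-2}$ of a
singular orbit up to time $T$. For large $T$, we have $\lambda\leq\eta$ along
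them. Integrating over $a'$ gives $\tail_\eta(T)\geq cT^{-2n-3(n-1)}$. With
Proposition~\ref{prop:lower}, this proves Theorem~\ref{thm:gap}(2).\qed

\subsection{The case without a neutral cone}

We start with a large deviation upper bound of a familiar kind, see~\cite{You}.

\begin{lem}\label{lem:ld}
Let $g:SM\to\R$ be continuous. Suppose that there is no $\epsilon>0$ for which
$\mu\{S_Tg\leq\epsilon T\}$ decays exponentially. Then some ergodic measure $\nu$
satisfies the entropy formula and $\int g\dd\nu\leq0$.
\end{lem}
\begin{proof}
Put $\chi=\tr U^+$. Given $\epsilon>0$, choose a small $\delta$ such that $\chi$
varies by at most $\epsilon$ on balls of radius $\delta$. Consider the vectors of
a given fiber whose orbits stay within $\delta$ of the orbit of $x$ up to time
$T$. In $\tM$, their endpoints lie in a piece of sphere of bounded area.
By~\eqref{eq:U}, $A\geq c\exp(S_T\chi(x)-\epsilon T)$ at these endpoints. Hence
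the Bowen ball of $x$, of length $T$ and radius $\delta$, has measure at most
$C\exp(\epsilon T-S_T\chi(x))$.

For arbitrarily large $T$, the set $\{S_Tg\leq\epsilon T\}$ has measure at least
$e^{-\epsilon T}$. A maximal $(T,\delta)$-separated subset $\mathcal E_T$ of it
then satisfies $\sum_{x\in\mathcal E_T}e^{-S_T\chi(x)}\geq ce^{-2\epsilon T}$.
Average the empirical measures of the points of $\mathcal E_T$ with these weights,
and take a limit $\nu_\epsilon$. By the proof of the variational
principle~\cite[Theorem~9.10]{Wal},
\begin{equation*}
h_{\nu_\epsilon}(\phi_1)\geq\int\chi\dd\nu_\epsilon-2\epsilon,
\qquad\text{while}\quad\int g\dd\nu_\epsilon\leq\epsilon.
\end{equation*}
Entropy is upper semicontinuous for $C^\infty$ maps~\cite{New}. A limit as
$\epsilon\to0$ therefore satisfies the entropy formula and gives $g$ a nonpositive
integral. By Ruelle's inequality, almost all its ergodic components satisfy the
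formula, and one of them is as required.
\end{proof}

\begin{prop}\label{prop:cone}
If an ergodic measure $\nu$ satisfies the entropy formula and is carried by
singular vectors, then $M$ has a neutral cone.
\end{prop}
\begin{proof}
Let $k\geq1$ be the almost sure value of $\dim N$. If $k=n-1$, a typical vector is
a neutral cone of dimension zero. So we assume $k<n-1$. Let $Z=\supp\nu$. The
function $\dim N$ is upper semicontinuous. Hence it is at least $k$ on $Z$, and
$Z_0=\{x\in Z:\dim N(x)=k\}$ is open in $Z$ and invariant.

Fix $x_1\in Z_0$. For $w\in x^\perp$, with parallel extension $w(t)$ along
$\gamma_x$, consider the quadratic form
$\int_{-L}^L\langle\K w(t),w(t)\rangle\dd t$. It depends smoothly on $x$, and its
kernel contains $N(x)$. For large $L$, its kernel at $x_1$ equals $N(x_1)$. On a
neighbourhood $V$ of $x_1$ in $SM$, the eigenspaces of its $k$ smallest
eigenvalues then span a smooth field of subspaces $\tilde N(x)\subset x^\perp$.
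This field coincides with $N$ on $Z\cap V$. In particular, $N$ is continuous on
$Z_0$.

Let $w$ be a bounded smooth section of $\tilde N^\perp$ on $V$. Define continuous
vector fields on $V$ by $Y^\pm=(w,\pm U^\pm w)$. We claim that through every point
of $Z\cap V$ there is an integral curve of $Y^+$ contained in $Z$.

Consider first a typical point $x\in V$. By Theorem~\ref{thm:LY}, its unstable
manifold $W(x)$ is contained in $Z$. A vector tangent to $W(x)$ at a point $y$
gives a Jacobi field that tends to $0$ in the past. Such a field is normal, lies
in the graph of $U^+$, and is orthogonal to every parallel Jacobi field. For
$y\in W(x)\cap V$, comparing dimensions gives $T_yW(x)=E^+(y)$. By Peano's
theorem, $Y^+$ has a local integral curve in $W(x)$ through each such $y$.

We have to check that an integral curve starting from $x$ cannot reach the edge of
$W(x)$ while it remains in $V$. So let $\sigma$ be a curve of finite length in
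$Z_0$, tangent to $E^+$ and starting from $x$. Let $l(t)$ be the length of the
projection to $M$ of $\phi_{-t}\sigma$. It is comparable to the length of
$\phi_{-t}\sigma$, and it does not increase since $U^+\geq0$. The smallest
eigenvalue of $U^+$ on $N^\perp$ is continuous on $Z_0$ and positive almost
everywhere. It is thus bounded below on the intersection of $Z$ with a small ball
centered at a point of $Z_0$. When $\phi_{-t}x$ lies in the concentric ball of
half the radius, the initial part of the curve gives $l'(t)\leq-c\min(l(t),1)$. As
$x$ is typical, this happens for a set of times of positive density. So $l(t)$
decays exponentially, and the endpoint of $\sigma$ belongs to $W(x)$.

Consequently, an integral curve from a typical point can be continued inside
$W(x)\subset Z$, in both directions, until it leaves $V$. Typical points are dense
in $Z$, so the claim follows from the Arzel\`a--Ascoli theorem. Reversing time,
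the claim also holds for $Y^-$.

Now suppose that the restriction to $Z$ of a smooth function $g$ has a local
maximum at $x\in Z\cap V$. By the claim, $\dd g$ vanishes on $E^+(x)$ and on
$E^-(x)$. By~\eqref{eq:sum}, it vanishes on $(0,w)$ for every $w\in N(x)^\perp$.
We may therefore apply Theorem~\ref{thm:bony} in $V$ to the vector fields $(0,w)$,
where $w$ ranges over the smooth sections of $\tilde N^\perp$. These fields are
smooth and tangent to the fibers. A small piece of the orbit of $x_1$ is then a
smooth submanifold $F$ of a fiber, contained in $Z$, with
$T_yF\supset N(y)^\perp$ at each of its points. This is a neutral cone.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}(1)]
Suppose that $M$ has no neutral cone. By Lemma~\ref{lem:oseledets}, an invariant
measure with $\int\lambda\dd\nu=0$ is carried by singular vectors.
Lemma~\ref{lem:ld} with $g=\lambda$ and Proposition~\ref{prop:cone} show that
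$\tail_\eta$ decays exponentially for some $\eta>0$. Thus $M$ has tails of every
order. Theorem~\ref{thm:moments} and Corollary~\ref{cor:clt} give the statement on
H\"older functions. They also show that $\mu$ is ergodic.

Let $f$ be continuous with zero mean, and suppose that
$\mu\{S_Tf\leq-\epsilon T\}$ does not decay exponentially. Lemma~\ref{lem:ld} with
$g=f+\epsilon$ gives an ergodic measure $\nu\neq\mu$ satisfying the entropy
formula. By Proposition~\ref{prop:cone}, $N=0$ almost everywhere for $\nu$, so its
only zero exponent is that of the flow direction. By Theorem~\ref{thm:LY}, almost
every point of a typical weak unstable manifold is generic for $\nu$. The stable
lamination is absolutely continuous~\cite{PS}, so the generic points of $\nu$ have
positive Liouville measure. This contradicts the ergodicity of $\mu$. The same
argument applies to $-f$.
\end{proof}

\end{document}
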